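# Reflection positivity forces the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an ergodic random height function on $\mathbb Z^d$, $d\ge2$, or on the triangular lattice. We prove that if it has square-integrable increments and is reflection positive in all lattice mirrors through sites, then its scaling limit is a multiple, possibly zero, of the Gaussian free field (GFF). No small parameter, convexity, correlation inequality or integrability is assumed. In two dimensions we construct such Gibbs states for essentially arbitrary nearest-neighbour potentials, and for attractively interacting honeycomb dimers at every coupling. We also prove the convergence part of a conjecture of Lammers: the solid-on-solid model, and every other super-Gaussian height model, converges to a non-degenerate GFF throughout its delocalised phase, including the roughening point.

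## 1. Introduction

### 1.1 Previous results

Kenyon [K] proved that the dimer height function converges to the GFF. Giuliani, Mastropietro and Toninelli [GMT1, GMT2] showed that this survives a small non-integrable interaction. The question behind their work is whether the GFF describes rough surfaces in general, far from any solvable point. The strongest results I know are these.

- **Real heights.** Uniformly convex potentials were treated in [NS, GOS]. Buchholz, Cotar and Schweiger [BCS] cover, at all temperatures, even potentials satisfying essentially $V'(s)\ge\alpha s$ for $s\ge0$ and $|V''|\le C$.
- **Integer heights.** Bauerschmidt, Park and Rodriguez [BPR] treat the discrete Gaussian model at high temperature. Lammers [L] proves a logarithmic lower bound on the variance in the whole delocalised phase of a large class of models, and conjectures GFF convergence there.
- **Six-vertex model.** Duminil-Copin, Kozlowski, Lammers and Manolescu [DKLM] prove convergence for $\sqrt3\le c\le2$, using rotation invariance obtained from integrability. See [ADHLM] for bounded domains.
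- **Isotropy.** The preprint [R] derives rotation invariance of two-point functions of three-dimensional spin models from axis and diagonal reflection positivity, together with positivity of correlations.

Park and Wu [PW] also report a recent OpenAI preprint on height and spin models, which I know only at second hand. My understanding is that it and companion preprints claim GFF limits for some individual models (discrete Gaussian, six-vertex, Lipschitz), partly through reflection positivity. I claim no priority for those models and use none of that work.

### 1.2 Results

Let $\mathbb L$ be one of the following lattices.

- $\mathbb Z^d$, $d\ge2$, with standard basis $v_1,\dots,v_d$. Its *roots* are $\pm2v_i$ and $\pm v_i\pm v_j$, $i\ne j$.
- The triangular lattice of covolume one, with basis $v_1,v_2$ of equal length at angle $\pi/3$. Its roots are the six second-neighbour vectors.

Write $x=\sum x_iv_i$. For a root $r$, let $\theta_r$ be the reflection in the *mirror* $r^\perp$. Each hyperplane $\{x_i=0\}$ is a mirror. The lattice layers parallel to $r^\perp$ have spacing $|r|/2$, and no edge crosses a mirror.

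A *height function* is a random $h:\mathbb L\to\mathbb R$ modulo constants. Let $\mathcal F_A$ be generated by the differences $h(x)-h(y)$ with $x,y\in A$. Translations $\tau_x$ and reflections $\theta_r$ act on observables.

**Definition.** A height function is *fully reflection positive* (FRP) if its increments are in $L^2$, its law is invariant under all $\tau_x$ and $\theta_r$, and
$$\mathbb E[F\,\theta_rF]\ge0$$
for every root $r$ and every bounded real $\mathcal F_{\{x\cdot r\ge0\}}$-measurable $F$.

**Theorem 1.** *Let $h$ be FRP and ergodic under translations. There is $\sigma\in[0,\infty)$ with the following properties.*

*(a) For every $f\in C_c^\infty(\mathbb R^d)$ with $\int f=0$,*
$$N^{-(d+2)/2}\sum_x f(x/N)\,(h(x)-h(0))\ \Longrightarrow\ \mathcal N\big(0,\ \sigma^2\langle f,(-\Delta)^{-1}f\rangle\big),$$
*and the variances converge.*

*(b) If $d=2$, then as $|x|\to\infty$,*
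$$\operatorname{Var}(h(x)-h(0))=\Big(\frac{\sigma^2}{\pi}+o(1)\Big)\log|x|,\qquad \frac{h(x)-h(0)}{\sqrt{\log|x|}}\Longrightarrow\mathcal N\Big(0,\frac{\sigma^2}\pi\Big).$$

By linearity, (a) holds jointly in $f$. This is the notion of GFF convergence used in [GMT1].

Next let $d=2$, with heights in $\mathbb A=\mathbb R$ or $\mathbb Z$. Orient the edges of $\mathbb Z^2$ along $v_1,v_2$, and those of the triangular lattice along $v_1,\ v_2-v_1,\ -v_2$. Consider
$$H(h)=\sum_eV(\nabla_eh)-\lambda\,\#\{\text{strict local extrema of }h\},\qquad\lambda\ge0.\tag{1}$$
Here $V:\mathbb A\to\mathbb R\cup\{\infty\}$ is measurable and satisfies:

- On $\mathbb Z^2$, $V$ is even and $V(t)\ge c|t|-C$. On the triangular lattice, $V(t)\ge ct^2-C$.
- For some configuration $h_0$, the numbers $V(\nabla_eh_0+t)$ are bounded over all edges $e$ and all $t\in\mathbb A$ with $|t|\le c$.

**Theorem 2.** *Every model (1) has an ergodic FRP gradient Gibbs measure of finite specific free energy. Theorem 1 therefore applies to it. If $\mathbb A=\mathbb R$, $\lambda=0$, $V\in C^2$ and $\sup V''<\infty$, then $\sigma>0$.*

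This includes non-convex potentials at every temperature. It also includes **interacting dimers**. On the triangular lattice take $\mathbb A=\mathbb Z$, with $V=0$ on $\{1,-2\}$ and $V=\infty$ elsewhere. The edges with increment $-2$ are dual to a perfect matching of the honeycomb lattice, and the strict local extrema are the hexagons carrying three dimers. So (1) is the honeycomb version of the plaquette model of [GMT1], at arbitrary $\lambda\ge0$.

A potential $V:\mathbb Z\to\mathbb R$ is *super-Gaussian* if it is even, convex and unbounded, and its second difference is non-increasing on $\mathbb Z_{\ge0}$. Examples are $\beta|t|^\gamma$ for $1\le\gamma\le2$. Let $\mu_\Lambda$ be the corresponding model on $\mathbb Z^2$, with $\lambda=0$ and $h=0$ outside the finite set $\Lambda$. Call $V$ *delocalised* if $\operatorname{Var}_{\mu_\Lambda}h(0)\to\infty$ as $\Lambda\uparrow\mathbb Z^2$. The delocalised phase contains the transition points [L].

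**Theorem 3.** *Let $V$ be super-Gaussian and delocalised. As $\Lambda\uparrow\mathbb Z^2$, the gradient law under $\mu_\Lambda$ converges. The limit satisfies the conclusions of Theorem 1 with $\sigma\ge\sigma_0$, where $\sigma_0>0$ is universal.*

This is the GFF conjecture of [L], apart from its additional assertion that $\sigma$ is analytic in $V$. Section 7 gives applications to the six-vertex, XY and Ising models.

### 1.3 Scope and method

To my knowledge Theorems 1–3 are new. They have the following limits.

- They concern zero slope, and give neither a rate nor the value of $\sigma$.
- Theorem 2 does not assert uniqueness of the state, or determine the couplings at which the dimer model has $\sigma>0$.
- The square-lattice plaquette model of [GMT1] is not covered, because diagonal reflection positivity is unavailable there.

Section 3 identifies the covariance. It starts from the classical spectral representation (see [FILS, AD]) and combines several mirrors, as [R] does. Section 4 proves Gaussianity from second moments alone. It adapts the $H_{-1}$ method of Kipnis and Varadhan [KV] to processes that are reflection positive but not necessarily Markov. The principle that a free two-point function forces a free field goes back to the Jost–Schroer theorem. Section 5 uses a logarithmic profile, as in relative-entropy proofs of the Mermin–Wagner theorem.

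## 2. Consequences of reflection positivity

Let $\mathbb T$ be the dual torus, with Haar probability measure $dp$, and let $|p|$ denote the distance to $0$. Put $p_i=p\cdot v_i$ and $\hat g(p)=\sum_xg(x)e^{ip\cdot x}$. We write $\|\cdot\|_2$ for the $L^2(\mathbb P)$ norm and $\|\cdot\|$ for the $\ell^2$ norm. Set
$$\Sigma=\{p\in\mathbb T:\ e^{ip\cdot r}=1\text{ for every root }r\}.$$
For $\mathbb Z^d$, $\Sigma=\{0,(\pi,\dots,\pi)\}$. For the triangular lattice, $\Sigma$ consists of $0$ and the points $(p_1,p_2)=\pm(2\pi/3,-2\pi/3)$.

**(G)** *If $p\notin\Sigma$, the roots with $e^{ip\cdot r}\ne1$ span $\mathbb R^d$. In particular, the roots not orthogonal to a given non-zero vector span $\mathbb R^d$.*

To check this, call such roots good. On the triangular lattice three pairwise independent roots sum to zero, so if one is good then two are. On $\mathbb Z^d$, if $2v_i$ is good, then one of $v_i\pm v_j$ is good for each $j\ne i$. If no $2v_i$ is good, then $p\in\{0,\pi\}^d$ is non-constant, and both $v_i\pm v_j$ are good whenever $p_i\ne p_j$.

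### The Hilbert space of a mirror

Fix $r$ and write $\theta=\theta_r$. The form $\langle F,G\rangle=\mathbb E[\overline{\theta F}\,G]$ is positive semidefinite on $L^2(\mathcal F_{\{x\cdot r\ge0\}})$. It defines a Hilbert space $\mathcal H$ with $\|F\|_{\mathcal H}\le\|F\|_2$. By Cauchy–Schwarz,
$$\big\|\mathbb E[F\mid\mathcal F_{\{x\cdot r\le0\}}]\big\|_2\le\|F\|_{\mathcal H}.\tag{2}$$

The translation $\tau_r$ induces a self-adjoint operator $T_r$ with $0\le T_r\le1$. Symmetry follows from $\theta\tau_r=\tau_{-r}\theta$. Iterating $\|\tau_rF\|_{\mathcal H}^2\le\|F\|_{\mathcal H}\|\tau_{2r}F\|_{\mathcal H}$ shows that $T_r$ is a contraction. Finally, $\langle F,\tau_rF\rangle=\|\tau_vF\|_{\mathcal H}^2$ for any $v$ in the first positive layer, since $\theta v=v-r$.

If $U$ is real and $\mathcal F_{r^\perp}$-measurable, multiplication by $e^{iU}$ is unitary on $\mathcal H$.

For $m\ge1$ define
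$$\Pi_m=c_m\sum_B\prod_{r\in B}(2-\tau_r-\tau_{-r})^m,$$
where $B$ runs over the bases of $\mathbb R^d$ consisting of roots. Choose $c_m>0$ so that the Fourier symbol of $\Pi_m$ lies in $[0,1]$. By (G), this symbol vanishes exactly on $\Sigma$.

**Lemma 2.1.** *Let $h$ be FRP.*

*(a) For local $F,G\in L^2$, we have $|\mathbb E[G\,\tau_x\Pi_mF]|\le C(1+|x|)^{-2m}$.*

*(b) The spectral measure of a local $F\in L^2$ under translations has a smooth density on $\mathbb T\setminus\Sigma$.*

*(c) If $h$ is ergodic and $\ell$ is coprime to $6$, then $\tau_{\ell v_1}$ is ergodic.*

*Proof.* Suppose $x\cdot r$ is large and positive. After a fixed translation, $G$ lives in the negative half-space. Moreover $\tau_xF=\tau_r^nF'$, with $F'$ in the positive half-space and $n\ge c\,x\cdot r$. Since $\|T_r^n(1-T_r)^{2m}\|\le C_mn^{-2m}$, we get
$$|\mathbb E[G\,\tau_x(2-\tau_r-\tau_{-r})^mF]|\le C(1+|x\cdot r|)^{-2m}.$$
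For negative $x\cdot r$, use $-r$. Each basis $B$ contains a root with $|x\cdot r|\ge c|x|$. Absorbing the other factors into $F$ proves (a).

By (a), the spectral measure multiplied by the symbol of $\Pi_m$ has Fourier coefficients $O(|x|^{-2m})$. As $m$ is arbitrary, (b) follows.

By density, every $F\in L^2$ has absolutely continuous spectral measure off $\Sigma$. If $F$ is $\tau_{\ell v_1}$-invariant, its spectral measure is carried by the null set $\{e^{i\ell p_1}=1\}$. It is therefore carried by the intersection of this set with $\Sigma$, which is $\{0\}$. This proves (c). ∎

**Lemma 2.2.** *Almost every ergodic component of an FRP law is FRP.*

*Proof.* Let $u$ be real, bounded and translation invariant. Approximating $u$ by local functions and translating them shows that $u$ is measurable in every half-space. Reflection positivity applied to $u-\theta u$ gives $-\|u-\theta u\|_2^2\ge0$, so $\theta u=u$.

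Hence $\mathbb E[u\,\theta F]=\mathbb E[uF]$ for all $F$, and $\mathbb E[u^2F\theta F]\ge0$ for $F$ in the positive half-space. Thus reflection invariance and positivity hold conditionally on the invariant $\sigma$-field. Apply this to a countable generating algebra of bounded local functions. ∎

In Sections 3 and 4, $h$ is FRP and ergodic. Its increments are centred, because the mean slope is fixed by all reflections. For rapidly decreasing $g$ with $\sum g=0$, put $h(g)=\sum g(x)(h(x)-h(0))$. The spectral theorem for stationary increments gives a measure $S$ on $\mathbb T\setminus\{0\}$ with
$$\mathbb E|h(g)|^2=\int|\hat g|^2\,dS,\qquad\int|p|^2\,dS<\infty.$$
By Lemma 2.1(b), $S$ has a smooth density $S(p)$ off $\Sigma$.

## 3. The covariance

**Proposition 3.1.** *The limit $\sigma^2=\lim_{p\to0}|p|^2S(p)$ exists and is finite.*

*Proof.* **Step 1: one mirror.** Fix a root $r$ and put $n=r/|r|$. Write $p=k+\xi n$ with $k\perp n$, and set $\omega=\xi|r|/2$. For small $k\ne0$, the circle $k+\mathbb Rn\subset\mathbb T$ avoids $\Sigma$. Let
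$$m_j=\frac1{2\pi}\int_{-\pi}^{\pi}e^{ij\omega}S(k+\xi n)\,d\omega .$$
These numbers are real, even in $j$, and tend to zero.

Apply reflection positivity to $h(g)$, where $\hat g(p)=\hat\phi(p)\sum_{j=0}^J\alpha_je^{ijp\cdot v}$. Here $v$ is in the first positive layer, and $\phi$ is supported on the mirror, with smooth Fourier transform concentrating at $k$. In the limit, after absorbing the phases $e^{ijk\cdot v}$ into $\alpha_j$, we obtain
$$\sum_{j,l\ge0}\bar\alpha_j\alpha_l\,m_{j+l}\ge0.$$
By Hamburger's theorem, $m_j=\int z^j\,\nu_k(dz)$ for $j\ge0$, with $\nu_k$ a positive measure. Since $m_{2j}\to0$, it is carried by $(-1,1)$. Therefore, for $\omega\notin\pi\mathbb Z$,
$$S(k+\xi n)=\int\frac{(1-z^2)\,\nu_k(dz)}{(1-z)^2\cos^2(\omega/2)+(1+z)^2\sin^2(\omega/2)}.\tag{3}$$

**Step 2: Harnack inequality and concavity.** For $|\omega|\le\pi/2$, the logarithmic derivative of the denominator in (3) is at most $2/|\omega|$ in absolute value. Thus $|p\cdot n|\,|\partial_nS|\le2S$ on a punctured ball around $0$. By (G) and compactness of the unit sphere,
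$$|\nabla S(p)|\le C\,S(p)/|p|.\tag{4}$$
So on this ball either $S\equiv0$, in which case we are done, or $S>0$. In the second case put $D=1/S$ and
$$s=s(\xi)=(4/|r|)^2\sin^2(\omega/2)\sim\xi^2\qquad(\xi\to0).$$
The denominator in (3) is affine in $s$. Cauchy–Schwarz then gives $2(\partial_sS)^2\le S\,\partial_s^2S$. This says that
$$D(k+\xi n)\text{ is a concave function of }s.\tag{5}$$
By continuity, (5) also holds for $k=0$, $\xi>0$. Since $D>0$, the ratio $D(\xi n)/s(\xi)$ increases to a limit $a_r\in(0,\infty]$ as $\xi\downarrow0$.

By (4), $D(p)\asymp D(|p|n)$. If some $a_r$ is infinite, the proposition holds with $\sigma=0$. Otherwise $D(p)\asymp|p|^2$, and by (4) the functions $\varepsilon^{-2}D(\varepsilon p)$ are precompact for locally uniform convergence on $\mathbb R^d\setminus\{0\}$.

Let $D_*$ be a subsequential limit as $\varepsilon\to0$, extended continuously by $D_*(0)=0$. Put
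$$a=\min_ra_r,\qquad U(p)=D_*(p)-a|p|^2.$$
It suffices to show that $U=0$.

**Step 3: monotonicity.** Take $k\ne0$, $0\le\xi_1<\xi_2$, and a small fixed $\eta>0$. For small $\varepsilon$, (5) gives
$$\frac{D(\varepsilon k+\varepsilon\xi_2n)-D(\varepsilon k+\varepsilon\xi_1n)}{s(\varepsilon\xi_2)-s(\varepsilon\xi_1)}\ \ge\ \frac{D(\varepsilon k+\eta n)-D(\varepsilon k+\varepsilon\xi_1n)}{s(\eta)-s(\varepsilon\xi_1)}.$$
Let $\varepsilon\to0$ and then $\eta\to0$. The right side tends to $a_r\ge a$. Hence, for every root,
$$U(k+\xi n)\text{ is a concave non-decreasing function of }\xi^2.\tag{6}$$

**Step 4: all mirrors.** Among the minimisers of $U$ on a closed ball centred at $0$, choose one of least norm. By (6), projecting it onto a mirror does not increase $U$. So it lies on every mirror and equals $0$. Thus $U\ge0$.

Suppose $U(p)=0$ and $p\cdot r\ne0$. By (6), $U$ vanishes on the segment from $p$ to $\theta_rp$. A concave non-decreasing function that is initially constant stays constant, so $U=0$ on the whole line $p+\mathbb Rr$.

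Let $E$ be a maximal linear subspace on which $U$ vanishes. It is non-zero, because $U=0$ on $\mathbb Rr$ when $a_r=a$. If a root $r$ is not orthogonal to $E$, the previous paragraph and continuity give $U=0$ on $E+\mathbb Rr$. Hence $r\in E$. By (G), $E=\mathbb R^d$. ∎

## 4. Gaussianity

Call a sequence $Z_N$ of centred variables, bounded in $L^2$, *asymptotically Gaussian* if
$$\mathbb Ee^{itZ_N}-e^{-t^2\mathbb EZ_N^2/2}\to0\quad\text{for every real }t.$$
This property is stable under approximation in $\limsup_N\|\cdot\|_2$. We prove it for sums over sublattices of increasing dimension. The index $N$ is usually suppressed.

Let $\mathbb L_q=\mathbb Zv_1+\dots+\mathbb Zv_q$. A rapidly decreasing $a:\mathbb L_q\to\mathbb R$ is *$\delta$-slow* if $\hat a$ is supported in $\{|p_1|,\dots,|p_q|\le\delta\}$. For $q=0$ such a weight is just a number. Let $\mathcal V$ be the space of variables $h(g)$ with $g$ real, finitely supported and of sum zero. For $X=h(g)\in\mathcal V$ put
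$$X(a)=\sum_xa(x)\,\tau_xX,\qquad\rho_X(p)=|\hat g(p)|^2S(p).$$

The slab $\{|p_1|\le1\}$ meets $\Sigma$ only at $0$. By Proposition 3.1, $\rho_X$ is bounded on this slab and continuous away from $0$. Let $1\le q\le d-1$. Bounded convergence gives, uniformly over $\delta$-slow $a$ as $\delta\to0$,
$$\mathbb EX(a)^2=(\kappa_q(X)+o(1))\|a\|^2,\qquad\kappa_q(X)=\int_{p_1=\dots=p_q=0}\rho_X.\tag{7}$$
The last integral is with respect to Haar probability measure. Consider the statement:

**$(A_q)$** *For every $X\in\mathcal V$ and every $\ell^2$-bounded sequence of $\delta_N$-slow weights $a$ on $\mathbb L_q$ with $\delta_N\to0$, the sequence $X(a)$ is asymptotically Gaussian.*

### 4.1 A criterion

The next lemma is a variant of the martingale central limit theorem.

**Lemma 4.1.** *Fix $1\le q\le d$, $Y\in\mathcal V$ and $w\in\mathbb L_q\setminus\mathbb L_{q-1}$. If $q=1$, assume that $\tau_w$ is ergodic. If $q\ge2$, assume $(A_{q-1})$. For each $N$ let*
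$$y_j=\tau_{jw}Y(a_j)+e_j\qquad(j\in\mathbb Z)$$
*be real and centred, with $\sum_j\|y_j\|_2<\infty$. Suppose the $a_j$ are $\delta_N$-slow on $\mathbb L_{q-1}$, with $\delta_N\to0$, and*
$$\sum_j\|a_j\|^2=O(1),\qquad\sum_j\|a_{j+1}-a_j\|^2\to0,\qquad\sum_j\|e_j\|_2^2\to0.\tag{8}$$
*Put $Z_j=\sum_{l<j}y_l$ and $Z=\sum_ly_l$. Suppose that for all large $N$ and all real $t$,*
$$\sum_j\big|\mathbb E[y_je^{itZ_j}]\big|\le\varepsilon|t|.\tag{9}$$
*Then $\limsup_N|\mathbb Ee^{itZ}-e^{-t^2\mathbb EZ^2/2}|\le2\varepsilon t^2$.*

*Proof.* Let $b=b^N$ be any sequence of $\delta_N$-slow unit vectors on $\mathbb L_{q-1}$. We claim that $Y(b)^2$ is uniformly integrable, and that
$$\limsup_N\ \mathbb E\Big|\frac1K\sum_{m=0}^{K-1}\tau_{mw}Y(b)^2-\mathbb EY(b)^2\Big|\le\eta_K,\tag{10}$$
where $\eta_K\to0$ does not depend on the sequence.

For $q=1$ this is the ergodic theorem. For $q\ge2$, apply $(A_{q-1})$ and (7) to linear combinations of the $\tau_{mw}Y$. The sequence $(\tau_{mw}Y(b))_m$ converges in finite-dimensional law, with second moments, to a stationary Gaussian sequence with covariance
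$$\int_{p_1=\dots=p_{q-1}=0}e^{imp\cdot w}\rho_Y .$$
This tends to zero as $m\to\infty$, so the limit is ergodic and the claim follows. Since $b^N$ was arbitrary, both assertions hold uniformly in $b$ as $N\to\infty$.

By (8), $\sup_j\|a_j\|^2\le\sum_j\big|\|a_{j+1}\|^2-\|a_j\|^2\big|\to0$. Hence $s_j=\mathbb Ey_j^2$ satisfies $\sup_js_j\to0$ and $s=\sum_js_j=O(1)$. Uniform integrability gives
$$\sum_j\mathbb E[y_j^2|\zeta_j|]\to0\quad\text{whenever }|\zeta_j|\le2\text{ and }\sup_j\mathbb E|\zeta_j|\to0.\tag{11}$$

Put $F_j=\exp\big(itZ_j-\frac{t^2}2\sum_{l\ge j}s_l\big)$. Telescoping, Taylor's formula and (11) give
$$\mathbb Ee^{itZ}-e^{-t^2s/2}=it\sum_j\mathbb E[F_jy_j]-\frac{t^2}2\sum_j\mathbb E[F_j(y_j^2-s_j)]+o(1).$$
By (9), the first term has modulus at most $\varepsilon t^2$.

For the second term, split $\mathbb Z$ into intervals of length $K$, and let $j^*$ be the first index of the interval containing $j$. By (11) and (8), at a cost $o(1)$ we may replace $F_j$ by $F_{j^*}$, $y_j$ by $\tau_{jw}Y(a_{j^*})$, and $s_j$ by $\mathbb EY(a_{j^*})^2$. Then (10) bounds the sum by $C\eta_K+o(1)$. As $K$ is arbitrary, this term tends to zero.

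Finally, divide (9) by $|t|$ and let $t\to0$ at fixed $N$. This gives $\sum_j|\mathbb E[y_jZ_j]|\le\varepsilon$. Hence $|\mathbb EZ^2-s|\le2\varepsilon$, and the lemma follows. ∎

### 4.2 Sums inside a layer

**Proposition 4.2.** *$(A_q)$ holds for $1\le q\le d-1$.*

*Proof.* We use induction on $q$. Let $\Pi=\Pi_{d+4}$. For $X\in\mathcal V$ we have $X-(1-\Pi)^nX\in\Pi\mathcal V$, while $\kappa_q((1-\Pi)^nX)\to0$ as $n\to\infty$. By (7), we may assume that $X\in\Pi\mathcal V$. By Lemma 2.1(a), its covariances are then summable, so $\|X(a)\|_2\le C\|a\|$ for all weights $a$.

Suppose $X$ depends only on sites with $|x_q|\le R$. Let $r$ be the root with $\theta_rx=x-x_qr$. For a weight $b$ on $\mathbb L_{q-1}$ and $n>R$, (2) and Lemma 2.1(a) give
$$\big\|\mathbb E[\tau_{nv_q}X(b)\mid\mathcal F_{\{x_q\le0\}}]\big\|_2^2\le\sum_{x,y}b(x)b(y)\,\mathbb E[\theta_rX\cdot\tau_{y-x+nr}X]\le Cn^{-4}\|b\|^2.\tag{12}$$

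Fix $\ell$ coprime to $6$. Put
$$w=\ell v_q,\qquad Y=\sum_{n=0}^{\ell-1}\tau_{nv_q}X,\qquad a_j=a(\cdot+jw)|_{\mathbb L_{q-1}},\qquad y_j=\tau_{jw}Y(a_j).$$
Then $Z=X(a')$, where $a'$ is constant along blocks of length $\ell$ in direction $v_q$ and $\|a-a'\|\le\ell\delta_N\|a\|\to0$. Conditions (8) hold. For large $N$, with $C$ independent of $\ell$,
$$\sum_j\|a_j\|^2\le C/\ell,\qquad\sum_j\|y_j\|_2^2\le C.$$

The variable $y_j$ is measurable with respect to $\mathcal G_j=\mathcal F_{\{x_q\le(j+1)\ell+R\}}$. Summing the square root of (12) over a block, and using the trivial bound when $n\le R$, gives
$$\|\mathbb E[y_j\mid\mathcal G_{j-m}]\|_2\le\gamma_m\|a_j\|,\qquad\sum_{m\ge1}\gamma_m\le C,$$
again uniformly in $\ell$. Now write
$$e^{itZ_j}-1=\sum_{m\ge1}\big(e^{itZ_{j-m+1}}-e^{itZ_{j-m}}\big).$$
The $m$-th term is $\mathcal G_{j-m}$-measurable and bounded by $|ty_{j-m}|$. Therefore
$$\sum_j|\mathbb E[y_je^{itZ_j}]|\le|t|\sum_m\gamma_m\sum_j\|a_j\|\,\|y_{j-m}\|_2\le C\ell^{-1/2}|t|.$$
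Apply Lemma 4.1, using Lemma 2.1(c) when $q=1$, and let $\ell\to\infty$. ∎

### 4.3 The last direction

In the last direction the correlations are no longer summable. Here we use the isotropy in Proposition 3.1.

**Proposition 4.3.** *Let $g=g_N$ be real, rapidly decreasing and of sum zero. Suppose that $\int|\hat g|^2|p|^{-2}dp\to I<\infty$, and that $\hat g\to0$ uniformly outside each neighbourhood of $0$. Then $\mathbb Eh(g)^2\to\sigma^2I$ and $h(g)\Rightarrow\mathcal N(0,\sigma^2I)$.*

*Proof.* The variance converges by Proposition 3.1. It remains to prove asymptotic Gaussianity.

Let $r$ be the root with $\theta_rx=x-x_dr$, and write $p=k+\xi n$ as before. Multiplying $\hat g$ by a smooth even cutoff, at a cost $o(1)$ in $L^2$, we may assume that $\hat g$ is supported in a compact subset of $\{|p|\le\delta_N,\ k\ne0\}$, where $\delta_N\to0$.

Fix an integer $L\ge1$, and put
$$w=Lr,\qquad\ell=|w|,\qquad T=T_r^L,\qquad\mathcal E(\Psi)=\langle\Psi,(1-T)\Psi\rangle\ge0.$$
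Below, constants $C$ do not depend on $L$, and $N$ is large depending on $L$.

**Step 1: layer covariances.** For small $k\ne0$ put
$$c_m(k)=\frac{|r|}{4\pi}\int_{|\xi|\le2\pi/|r|}e^{im\ell\xi}S(k+\xi n)\,d\xi.$$
For real weights $a,b$ on the mirror, with Fourier support at such $k$,
$$\langle h(a),T^mh(b)\rangle=\int\bar{\hat a}\,\hat b\,c_m\,dk,$$
where $dk$ is Haar probability measure on the dual of $\mathbb L_{d-1}$. Put $\varsigma=\sigma^2|r|/4$. As $k\to0$, Proposition 3.1 gives
$$|k|\,c_0\to\varsigma,\qquad|k|^2\sum_{m\ge0}c_m\to\frac\varsigma\ell,\qquad c_0-c_1\to\ell\,\varsigma_L,\tag{13}$$
where $\varsigma_L\to\varsigma$ as $L\to\infty$.

The first limit uses $\int d\xi/(|k|^2+\xi^2)=\pi/|k|$. The second uses $c_{-m}=c_m$ and Poisson summation:
$$\sum_{m\in\mathbb Z}c_m=\frac{|r|}{2\ell}\sum_{j=0}^{2L-1}S(k+2\pi jn/\ell).$$
Only the term $j=0$ is unbounded. The third uses bounded convergence and $\int(1-\cos\ell\xi)\,\xi^{-2}d\xi=\pi\ell$.

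**Step 2: decomposition into increments.** The lattice $\mathbb L'=\mathbb L_{d-1}+\mathbb Zw$ has index $2L$. Put $g'=2L\,g\,\mathbf 1_{\mathbb L'}$. Then $\hat g'$ is the sum of the translates of $\hat g$ by $2\pi jn/\ell$, $0\le j<2L$. The density $S$ is bounded near these points for $j\ne0$, and $\|g\|\to0$. Hence $\|h(g)-h(g')\|_2\to0$.

Define a real, rapidly decreasing $a$ on $\mathbb L'$ by
$$\hat g'=(e^{i\ell\xi}-1+\ell|k|)\,\hat a .$$
Near $0$, the multiplier has modulus $(1+o(1))\ell|p|$. Put $a_j=a(\cdot+jw)|_{\mathbb L_{d-1}}$. These weights are $C\delta_N$-slow, and
$$\sum_j\|a_j\|^2\le C/\ell,\qquad\sum_j\|a_{j+1}-a_j\|^2\to0.\tag{14}$$
Define $b_j$ on the mirror by $\hat b_j=\ell|k|\hat a_j$, and put $u_j=h(a_j)$ and $u_j'=h(b_j)$. Then
$$h(g')=Z=\sum_jy_j,\qquad y_j=\tau_{jw}(\tau_wu_j-u_j+u_j').$$
This has the form required in Lemma 4.1, with $Y=h(w)-h(0)$ and $e_j=\tau_{jw}u_j'$. By (13), $\|e_j\|_2^2\le C\ell^2\delta_N\|a_j\|^2$, so (8) holds. It remains to prove (9), with $\varepsilon\to0$ as $L\to\infty$.

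**Step 3: the drift is small.** In $\mathcal H$ put
$$\phi_j=\sum_{m\ge0}T^mu_j'-u_j.$$
The series converges, because $c_m(k)$ decays rapidly in $m$, uniformly on the support of $\hat b_j$. The class of $\tau_{-jw}y_j$ in $\mathcal H$ is $(1-T)\phi_j$. Expanding gives
$$\mathcal E(\phi_j)=\int|\hat a_j|^2\Big[\ell^2|k|^2\sum_{m\ge0}c_m-2\ell|k|c_0+(c_0-c_1)\Big]dk.$$
By (13), the bracket tends to $\ell\varsigma-2\ell\varsigma+\ell\varsigma_L$. This cancellation is where isotropy enters. With (14), it yields
$$\limsup_N\sum_j\mathcal E(\phi_j)\le C|\varsigma_L-\varsigma|.\tag{15}$$

**Step 4: an energy estimate.** Let $G_j=\theta\tau_{-jw}e^{-itZ_j}$. It has modulus one and lives in the positive half-space. Let $\Psi_j$ be its class in $\mathcal H$. Then
$$|\mathbb E[y_je^{itZ_j}]|=|\langle\Psi_j,(1-T)\phi_j\rangle|\le\mathcal E(\Psi_j)^{1/2}\mathcal E(\phi_j)^{1/2}.\tag{16}$$
With $U_j=u_j-u_j'$, the relation $Z_{j+1}=Z_j+y_j$ becomes
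$$\Psi_{j+1}=e^{-itu_j}\,T\,e^{itU_j}\Psi_j.$$
Both exponentials act unitarily, and $1-T\le1-T^2$. Hence
$$\mathcal E(e^{itU_j}\Psi_j)\le\|\Psi_j\|_{\mathcal H}^2-\|\Psi_{j+1}\|_{\mathcal H}^2.$$
Pairing $\Psi_j$ with the constant $1$ shows that $|\mathbb Ee^{itZ_j}|\le\|\Psi_j\|_{\mathcal H}\le1$. Summing over $j$,
$$\sum_j\mathcal E(e^{itU_j}\Psi_j)\le1-|\mathbb Ee^{itZ}|^2\le t^2\,\mathbb EZ^2.\tag{17}$$

To remove the factor $e^{itU_j}$, consider the function of a real variable
$$f(s)=\mathcal E(e^{isU_j}\Psi_j)=\|\Psi_j\|_{\mathcal H}^2-\mathbb E\big[\overline{\theta G_j}\;\tau_wG_j\;e^{is(\tau_wU_j-U_j)}\big].$$
It is non-negative, and $|f''|\le M_j:=\|\tau_wU_j-U_j\|_2^2$. Taylor's formula therefore gives $f'^2\le2M_jf$, and then
$$f(0)\le2f(t)+M_jt^2.$$
By (13),
$$M_j=2\int|\hat a_j|^2(1-\ell|k|)^2(c_0-c_1)\,dk\le C\ell\|a_j\|^2.$$
Together with (14) and (17), this proves $\sum_j\mathcal E(\Psi_j)\le Ct^2$ for all $t$.

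Now (15), (16) and Cauchy–Schwarz give (9) with $\varepsilon=C|\varsigma_L-\varsigma|^{1/2}+1/L$. Apply Lemma 4.1 with $q=d$, using Proposition 4.2, and let $L\to\infty$. ∎

*Proof of Theorem 1.* For (a), let $g_N$ be $N^{-(d+2)/2}f(\cdot/N)$ with its total mass subtracted at the origin. Poisson summation gives
$$\hat g_N(p)=N^{d/2-1}\hat f(Np)+O(|p|/N)$$
on the fundamental cell centred at $0$. So Proposition 4.3 applies with $I=\langle f,(-\Delta)^{-1}f\rangle$.

For (b), take $g=(\mathbf 1_x-\mathbf 1_0)/\sqrt{\log|x|}$. Since $\int_{\mathbb T}2(1-\cos p\cdot x)|p|^{-2}dp\sim\pi^{-1}\log|x|$, Proposition 4.3 applies with $I=1/\pi$. ∎

## 5. Proof of Theorem 2

The usual constructions do not suffice. A torus is not in general reflection positive in all directions at once, and limits of symmetric boxes need not be translation invariant. Instead, we switch the interaction off logarithmically slowly.

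Add a constant to $V$ so that its lower bound holds with $C=0$. On the triangular lattice the mirrors preserve our orientation of the edges. Thus (1) is reflection invariant in both cases.

**Step 1: compact heights.** Fix a large odd $M$ and take heights in $\mathbb A/M\mathbb Z$. Let $\eta_e\in[-M/2,M/2]$ represent the increment along $e$. Replace $V$ by $V_M=\min(V,M^2)$, and read off local extrema from the signs of the $\eta_e$. The Hamiltonian is now a sum of bounded terms $W_z$, indexed by edge midpoints and sites $z$.

Let $\chi\ge0$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$J(z)=\chi(\log|z|/\log L).$$
Let $P_L$ have density proportional to $\exp(-\sum_zJ(z)W_z)$ with respect to independent uniform heights.

The measure $P_L$ is reflection positive in every mirror through $0$. Indeed, no edge crosses the mirror, and a site $x$ on the mirror contributes the factor
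$$1+(e^{\lambda J(x)}-1)(F_+\theta F_++F_-\theta F_-).$$
Here $F_+$ (respectively $F_-$) indicates that $x$ is strictly higher (respectively lower) than all its neighbours in the closed positive half-plane. Expand these factors and condition on the mirror to obtain a sum of squares.

For a nearest-neighbour vector $v$, let $P_L^v$ be defined using $J(\cdot+v)$. It is a translate of $P_L$, so it has the same partition function. The relative entropies therefore satisfy
$$\sum_v\operatorname{Ent}(P_L\,|\,P_L^v)=\sum_z\Big(\sum_v[J(z+v)-J(z)]\Big)\mathbb E_{P_L}W_z.$$
The inner sum vanishes unless $\sqrt L/2\le|z|\le2L$, where it equals $c\,\Delta J(z)+O(|z|^{-3})$. Because $\log|z|$ is harmonic,
$$|\Delta J(z)|\le C|z|^{-2}(\log L)^{-2}.$$
So each relative entropy is $O_M(1/\log L)$. By Pinsker's inequality, $P_L-P_L^v\to0$ in total variation.

Local densities are bounded uniformly in $L$, so a subsequence converges on all bounded measurable local functions. The limit $P^M$ is Gibbs, translation invariant, and reflection positive in all mirrors.

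**Step 2: bounds uniform in $M$.** Let $\Lambda$ be an $n\times n$ box, and put $H_\Lambda=\sum_{e\subset\Lambda}V_M(\eta_e)$. Bound the partition function below using configurations near $h_0$. This shows that the density of $P^M$ in $\Lambda$, with respect to Lebesgue or counting measure, is at most
$$C^{n^2}e^{C_Mn}e^{-H_\Lambda},\tag{18}$$
with $C$ independent of $M$. Integration along a spanning tree gives $\mathbb Ee^{H_\Lambda/2}\le C^{n^2}e^{C_Mn}$.

By Jensen's inequality and $n\to\infty$, we get $\mathbb EV_M(\eta_e)\le C$. On the triangular lattice this bounds $\mathbb E\eta_e^2$.

On $\mathbb Z^2$, use the consequence $P^M(A)^2\le P^M(A\cap\theta A)$ of reflection positivity. Starting from a unit square and doubling it $k$ times in each direction gives, with $n=2^k+1$,
$$P^M(V_M(\eta_e)\ge t)^{4^k}\le P^M(H_\Lambda\ge4^kt/2).$$
Letting $k\to\infty$ yields $P^M(V_M(\eta_e)\ge t)\le Ce^{-t/4}$. So $\mathbb E\eta_e^2\le C$ here too.

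Let $\mathcal S_n$ be the entropy, differential if $\mathbb A=\mathbb R$, of the increments along a spanning tree of $\Lambda$. It does not depend on the tree. Split a box of side $kn$ into $k^2$ boxes joined by $k^2-1$ edges. Subadditivity and the moment bound give $\mathcal S_{kn}\le k^2(\mathcal S_n+C)$. By (18) and $k\to\infty$, we obtain $\mathcal S_n\ge-Cn^2$ uniformly in $M$.

**Step 3: the limit $M\to\infty$.** The moment and entropy bounds make the local densities of the tree increments tight and uniformly integrable. The circulation of $\eta$ around a face is a multiple of $M$, so it vanishes with probability tending to one. Hence a subsequence converges, on all bounded measurable local functions of $\eta$, to the law of an FRP height function. By semicontinuity, this law has finite specific free energy.

To verify the Gibbs property, fix a finite set $\Lambda$, and let $H$ now denote the sum of the terms of (1) involving $\Lambda$. For $\phi:\Lambda\to\mathbb A$ and local $F\ge0$,
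$$\mathbb E\big[(Fe^{-H})(\eta+\nabla\phi)\big]=\mathbb E\big[F(\eta)\,e^{-H(\eta-\nabla\phi)}\big].$$
Indeed, suppose $F$ is bounded and vanishes unless the relevant increments lie in a bounded set. Then the identity holds under $P^M$ for large $M$, with $V_M$ in place of $V$, by a change of variables. It passes to the limit because $e^{-V_M}\to e^{-V}$ uniformly, and extends by monotone convergence.

The conditional partition function is finite. It is almost surely positive, because the local laws have densities and the energy is almost surely finite. Divide $F$ by it and integrate over $\phi$ to obtain the DLR equations.

Almost every ergodic component is Gibbs and has finite specific free energy. By Lemma 2.2, almost every component is also FRP. This proves existence.

**Step 4: positivity.** Suppose $\mathbb A=\mathbb R$, $\lambda=0$ and $V''\le K$. For finitely supported $\phi$, condition on the line $h+\mathbb R\phi$. The coordinate along this line has density $e^{-U}$ with $U''\le K\|\nabla\phi\|^2$. The Cramér–Rao inequality gives
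$$\operatorname{Var}h(g)\ge\frac{(\sum_xg(x)\phi(x))^2}{K\|\nabla\phi\|^2}.$$
Take $g=g_N$ from the proof of Theorem 1(a), and $\phi=f(\cdot/N)$ with $f\ne0$. The right side has a positive limit, so $\sigma>0$. ∎

## 6. Proof of Theorem 3

We use four known facts about super-Gaussian potentials. The first two hold on finite connected graphs with $h$ pinned to zero on a non-empty set.

- **(F1)** The law of $h$ satisfies the FKG lattice condition, and its one-site marginals are log-concave [S].
- **(F2)** The law of $|h|$ satisfies the FKG lattice condition [LO]. Thus pinning more sites to zero decreases $|h|$ stochastically.
- **(F3)** If $V$ is delocalised and $\Lambda_n=(-n,n)^2\cap\mathbb Z^2$, then $\operatorname{Var}_{\mu_{\Lambda_n}}h(0)\ge T_{\rm gap}\log n$ for $n\ge8000$, with a universal $T_{\rm gap}>0$ [L].
- **(F4)** On $\mathbb Z^2$ there is only one ergodic gradient Gibbs measure of zero slope and finite specific free energy [S].

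**Step 1: the pinned measures converge.** On a large torus pinned at $0$, the spanning-tree and Jensen argument of Section 5 gives $\mathbb EV(\nabla_eh)\le C$. By (F2), $\mu_{\Lambda\setminus\{0\}}[|h(x)|]\le C|x|$ for every $\Lambda$. By symmetry and log-concavity, $h(x)$ then has exponential tails and $\mu_{\Lambda\setminus\{0\}}(h(x)=0)\ge c_x>0$, both uniformly in $\Lambda$.

Given $|h|$, the signs form a ferromagnetic Ising model. Its couplings are $\frac12[V(a+b)-V(a-b)]$, where $a,b$ are the absolute heights at the ends of an edge. By convexity, these couplings increase with $a$ and $b$.

By Griffiths' inequalities and (F2), the quantity
$$\mu_{\Lambda\setminus\{0\}}\Big[F(|h|)\prod_{x\in A}\operatorname{sgn}h(x)\Big]$$
increases with $\Lambda$, for every finite $A$ and every bounded increasing local $F\ge0$. These expectations determine the law. Hence $\mu_{\Lambda\setminus\{0\}}$ converges to a limit $\mu$ that does not depend on the exhaustion.

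**Step 2: the pinning can be removed.** Fix $x\ne0$ and, under $\mu_\Lambda$, put
$$m(k)=\mathbb E[h(x)-h(0)\mid h(0)=k].$$
Given $h(0)=k$, the field $h-k$ equals $0$ at the origin and $-k$ outside $\Lambda$. By (F1), it is stochastically decreasing in $k$. Since $m(0)=0$,
$$\mathbb E|m(h(0))|=-\mathbb E[(h(x)-h(0))\operatorname{sgn}h(0)].$$
The same expression with $0$ and $x$ exchanged is non-negative. Adding the two gives
$$\mathbb E|m(h(0))|\le\mathbb E\big[(h(x)-h(0))(\operatorname{sgn}h(x)-\operatorname{sgn}h(0))\big]\le4\sum_{k,l\ge0}(k+l)P(k,-l),$$
where $P$ is the joint law of $(h(0),h(x))$.

The FKG lattice condition passes to marginals, so $P(k,-l)P(0,0)\le P(k,0)P(0,-l)$. The bounds of Step 1, with pinning at $0$ and at $x$, now give
$$\mathbb E|m(h(0))|\le C_x\frac{\mu_\Lambda(h(0)=0)\,\mu_\Lambda(h(x)=0)}{P(0,0)}\le C_x'\,\mu_\Lambda(h(0)=0).$$
The right side tends to zero, because the law of $h(0)$ is log-concave and its variance diverges.

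Couple $h-k$ given $h(0)=k$ monotonically with $\mu_{\Lambda\setminus\{0\}}$. Since heights are integers, the two fields differ at $x$ with probability at most $|m(k)|$. A union bound shows that the law of $h-h(0)$ under $\mu_\Lambda$ also converges to $\mu$.

**Step 3: conclusion.** The gradient limit does not depend on the exhaustion, so it is invariant under all lattice symmetries. It is Gibbs, and exhaustion by centred squares shows that it is FRP.

By Lemma 2.2, its ergodic components have zero slope. They have finite specific free energy, because $V$ grows at most quadratically. By (F4), $\mu$ is ergodic, and Theorem 1 applies.

Finally, let $n=|x|_\infty$ be large. By (F2) and (F3),
$$\mu[(h(x)-h(0))^2]\ge\mu_{x+\Lambda_n}[h(x)^2]\ge T_{\rm gap}\log n.$$
Theorem 1(b) gives $\sigma^2\ge\pi T_{\rm gap}$. ∎

## 7. Further applications

**Corollary 4.** *Theorem 1 applies, with $\sigma>0$, to each of the following fields.*

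1. *The zero-slope six-vertex height function with $a=b=1$ and $1\le c\le2$.*
2. *The transverse spin $\sin\vartheta_x$ of the nearest-neighbour XY model on $\mathbb Z^d$, $d\ge3$, in the state with boundary condition $\vartheta=0$, whenever $m=\mathbb E\cos\vartheta_0>0$.*
3. *The spin field of the critical nearest-neighbour Ising model on $\mathbb Z^d$, for every $d\ge5$.*

*Proof.* 1. This measure is the ergodic limit of measures with flat boundary conditions, and it has logarithmic variance [DKMO, GL, DKLM]. Take symmetric domains. Up to normalisation, each diagonal pair of equal heights has weight $c$. Such a pair can cross a mirror only as $\{x,\theta x\}$. It then contributes
$$1+(c-1)\sum_k\mathbf 1_{h(x)=k}\mathbf 1_{h(\theta x)=k},$$
which preserves reflection positivity for $c\ge1$. So the measure is FRP, and Theorem 1(b) gives $\sigma>0$.

2. This state exists and is translation invariant and ergodic [MMP]. As a limit of nearest-neighbour measures in centred cubes, it is FRP.

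Let $\partial=\sum_x\phi(x)\,\partial/\partial\vartheta_x$, with $\phi$ finitely supported. Integration by parts gives
$$m\sum_xg(x)\phi(x)=\beta\,\mathbb E[h(g)\,\partial H],\qquad\beta\,\mathbb E(\partial H)^2=\mathbb E\,\partial^2H\le\|\nabla\phi\|^2.$$
This yields Mermin's bound $\operatorname{Var}h(g)\ge m^2(\sum g\phi)^2/(\beta\|\nabla\phi\|^2)$. As in Step 4 of Section 5, $\sigma>0$.

3. The critical Gibbs state is unique, so it is centred, ergodic and FRP. Thus $S$ is the spectral measure of the spins themselves. If $\sigma$ were zero, Proposition 3.1 would show that the variance of $N^{-(d+2)/2}\sum f(x/N)h(x)$ tends to zero for every $f\in C_c^\infty$. For $f\ge0$, $f\ne0$, this contradicts the bound $\mathbb E[h(0)h(x)]\ge c|x|^{2-d}$ of Duminil-Copin and Panis [DP]. ∎

In the Ising case, Gaussianity of subsequential limits is due to Aizenman and Fröhlich. The corollary adds the existence of the limit and identifies it as the GFF.
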